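\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}

\newcommand{\cost}{\mathsf{cost}}
\newcommand{\loss}{\mathsf{loss}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\kmeans}{\textsc{$k$-Means}\xspace}
\newcommand{\kmed}{\textsc{$k$-Median}\xspace}
\newcommand{\kmo}{\textsc{$k$-MeansOut}\xspace}

\title{Keeping Both Budgets:\\ An $(11/4+\epsilon)$-Approximation for Euclidean $k$-Means with Outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given points in $\real^d$ and integers $k$ and $m$, the $k$-means problem with outliers asks for $k$ centers and $m$ discarded points such that the sum of squared distances from the remaining points to their nearest centers is smallest. We give a randomized $(11/4+\epsilon)$-approximation that violates neither budget. For fixed $\epsilon$ it runs in polynomial time, with $k$, $m$ and $d$ all part of the input. The best ratio in the literature is $9+\epsilon$, and it is $11/3+\epsilon$ for the special case without outliers. The algorithm has two parts. The first rounds the natural linear program using a constant number of extra centers. The second is a black-box reduction that removes the extra centers from any $\alpha$-approximation, at ratio $\max\{\alpha,5/2\}+\epsilon$.
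\end{abstract}

\section{Introduction}

Euclidean \kmeans is the most widely used model of clustering. The input is a set $X\subseteq\real^d$ and an integer $k$, and one looks for a set $S$ of $k$ centers that minimizes
\[ \cost(X,S)=\sum_{j\in X}\min_{s\in S}\|j-s\|^2 . \]
Since distances are squared, a few stray points can determine the solution. The standard remedy \cite{CKMN} is to let the algorithm ignore $m$ points of its choice. We call this problem \kmo.

The second budget makes approximation much harder, because the natural linear program (LP) now has an unbounded integrality gap \cite{KLS}. Agrawal, Inamdar, Saurabh and Xue \cite{AISX} showed that outliers cost only an additive $\epsilon$ in the ratio if one allows a running time of $f(k,m,\epsilon)\cdot n^{O(1)}$. They asked whether the dependence on $m$ is needed to match the outlier-free guarantees. In polynomial time the published Euclidean guarantees are far apart: $11/3+\epsilon$ without outliers \cite{BGHLSVWW}, and $9+\epsilon$ with them \cite{Jiang}.

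\paragraph{Our Results.}
We give a randomized $(11/4+\epsilon)$-approximation for Euclidean \kmo whose running time is polynomial for each fixed $\epsilon$. It opens at most $k$ centers and discards at most $m$ points. Thus the guarantee that follows from combining \cite{AISX} and \cite{BGHLSVWW} can be surpassed with no exponential dependence on $m$ or on $k$. The ratio is also below $1+8/e\approx 3.94$, the hardness bound for general metrics \cite{JMS}. The result combines two statements.
\begin{itemize}
\item With $O_\epsilon(1)$ extra centers and no extra outliers, the natural LP can be rounded within a factor of $11/4+\epsilon$ (Theorem~\ref{thm:pseudo}).
\item Any $\alpha$-approximation that uses a constant number of extra centers gives a true $(\max\{\alpha,5/2\}+\epsilon)$-approximation (Theorem~\ref{thm:reduction}).
\end{itemize}
The centers may be restricted to a given set or placed anywhere in $\real^d$. We do not show that $11/4$ is optimal.

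\paragraph{Our Techniques.}
We start from the iterative randomized rounding of Byrka et al.\ \cite{BGHLWW} and use their type of potential function. Fractional facilities open at random, and each opening closes some fractional mass nearby. In \cite{BGHLWW}, a facility is closed by its nearest unit of mass, and the analysis is done for each client separately. We instead close a facility according to how many of its clients it shares with the opened one. A displaced client then moves along a short random walk in the assignment graph. In Euclidean space the cross terms in the squared length of such a walk cancel on average. This is the phenomenon behind the Markov type of Hilbert space \cite{Ball}. Partially served clients break the symmetry of the walk, and we restore it with weights obtained from a fixed point (Lemma~\ref{lem:loss}).

This process meets both budgets in expectation. We measure its deviations against the set of budget changes that the LP can absorb at constant-factor cost. In the resulting norm the process has bounded total variation. After a constant number of large jumps are damped, the final deviation is small enough to be repaired cheaply.

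It remains to remove the extra centers. Either the optimum barely needs its last few centers, or almost all optimal clusters are tight and isolated. In the latter case we split the clients into cells and apply dynamic programming. The danger is that a client falls into the cell of a dense group of outliers. However, such groups also supply replacements for the lost clients at a known price, and a random choice of cells balances the two costs at ratio $5/2$.

\paragraph{Related Work.}
Chen \cite{Chen} gave the first constant approximation for \kmed with outliers. For \kmo, Krishnaswamy, Li and Sandeep \cite{KLS} obtained $53.002+\epsilon$, and Jiang \cite{Jiang} obtained $9+\epsilon$, both in general metrics. Proposition~\ref{prop:kls} is a variant of the rounding in \cite{KLS}. The plan of treating isolated clusters by cells and a dynamic program is from \cite{Jiang}. The radii that we use are in the style of Mettu and Plaxton \cite{MP}. Without outliers, extra centers were removed by Li and Svensson \cite{LS}, and instances that are sensitive to the loss of a center were treated by Awasthi, Blum and Sheffet \cite{ABS}.

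For outlier-free Euclidean \kmeans, the ratio $11/3+\epsilon$ improved on the $3+\ln 2+\epsilon$ of Anand et al.\ \cite{Anand}. The paper \cite{BGHLSVWW} also splits large rounding steps, in order to control the single budget $k$.

\section{Preliminaries}

\paragraph{$k$-means with outliers.}
An instance $(X,F,k,m)$ consists of a multiset $X$ of \emph{clients} and a set $F$ of \emph{facilities}, both with rational coordinates in $\real^d$, and two integers. Put $n=|X|+|F|$, $c_{ij}=\|i-j\|^2$ and $\dist(p,S)=\min_{s\in S}\|p-s\|$. Let $\cost_m(X,S)$ be the sum of all but the $m$ largest values $\dist(j,S)^2$, $j\in X$. Let $\opt_k$ be its minimum over $S\subseteq F$ with $|S|\le k$. Clients that are not discarded are \emph{inliers}. Randomized algorithms must succeed with high probability. We assume $0<\epsilon\le 1/200$ and write $t_+=\max\{t,0\}$.

\paragraph{Fractional solutions.}
A \emph{fractional solution} is a pair $(x,y)$ with $0\le x_{ij}\le y_i$ and $u_j:=\sum_i x_{ij}\le 1$. Its cost is $\sum_j D_j$, where $D_j=\sum_i x_{ij}c_{ij}$. Its \emph{size} is $|y|=\sum_i y_i$, and its \emph{outlier mass} is $\sum_j(1-u_j)$. The pair (size, outlier mass) is its \emph{profile}. Profiles are compared coordinatewise. The natural LP minimizes the cost subject to the profile being at most $(k,m)$. We sometimes give clients \emph{demands} $\mu_j\ge0$ that multiply their costs.

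\paragraph{Pieces.}
We cut the mass of a facility $i$ at the values $x_{ij}$. This gives at most $n$ co-located \emph{pieces}, and possibly some unused mass. A piece $l$ has a mass $y_l\in(0,1]$ and a nonempty set $C_l$ of clients, each of which uses all of it. If $F_j$ denotes the set of pieces used by $j$, then $u_j=y(F_j)$ and $D_j=\sum_{l\in F_j}y_lc_{lj}$.

\paragraph{A constant-factor rounding.}
We need the rounding of \cite{KLS} with two weighted coverage constraints, so we include a proof. We will apply it only to solutions of very small cost.

\begin{proposition}\label{prop:kls}
Let $(x,y)$ be a fractional solution of cost $L$ under demands $\mu$, and let $w,w'\in\real_{\ge0}^X$. In polynomial time we can find $T\subseteq F$ with $|T|\le|y|+6$, and $z\in[0,1]^X$ with $z_j=1$ whenever $u_j=1$, such that
\[ \sum_j\mu_jz_j\dist(j,T)^2\le100L,\qquad \sum_jw_j(1-z_j)\le\sum_jw_j(1-u_j), \]
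and the second inequality also holds for $w'$.
\end{proposition}

\begin{proof}
Work with pieces. Round each positive distance up to a power of two, and call the rounded distances $d'_{ij}$. We maintain an LP over $y\in[0,1]^{\text{pieces}}$. Each client is \emph{partial} or \emph{full}, and initially all are partial.
\begin{itemize}
\item A partial client has the constraint $y(F_j)\le1$, the value $z_j=y(F_j)$, and the cost term $\sum_{i\in F_j}y_i(d'_{ij})^2$.
\item A full client has $R_j=\max_{i\in F_j}d'_{ij}$ and $B_j=\{i\in F_j:d'_{ij}<R_j\}$. It has the constraint $y(B_j)\le1$, the value $z_j=1$, and the cost term $\sum_{i\in B_j}y_i(d'_{ij})^2+(1-y(B_j))R_j^2$.
\end{itemize}
We also keep a set $P$ of full clients with disjoint sets $F_p$, initially empty, and require $y(F_p)=1$ for $p\in P$. Three more constraints bound the size and the two weighted sums by their initial values. The objective is the demand-weighted sum of the cost terms, initially at most $4L$.

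If the constraint of a partial client $j$ is tight, make $j$ full. If a full client $j$ has $y(B_j)=1$, remove it from $P$ and replace $F_j$ by $B_j$. After either update, consider the members $p\in P$ with $F_p\cap F_j\neq\emptyset$. If all of them have $R_p>R_j$, evict them and insert $j$. These updates preserve feasibility and the objective value. When no update applies, move to an optimal vertex, and stop if still none applies. Each update makes a client full or shrinks its set, so there are polynomially many.

Suppose the final vertex has $f$ fractional coordinates. An equation $y(F_p)=1$ that contains one of them contains at least two. Hence $f\le f/2+3$, so $f\le6$. Let $T$ be the support of $y$.

If $p$ ever belongs to $P$ with radius $R$, then $\dist(p,T)\le3R$. We see this by backward induction on time. If $p$ stays unchanged, then $\dist(p,T)\le R$. If its set shrinks, it re-enters $P$ with a smaller radius. If it is evicted, then $\dist(p,T)\le R+R/2+3R/2$. Consequently every full client has $\dist(j,T)\le5R_j$. So for a full client with $y(B_j)=0$, the value $\dist(j,T)^2$ is at most $25$ times its cost term. For every other client, $z_j\dist(j,T)^2$ is at most its cost term.
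\end{proof}

\section{Euclidean $k$-Means with Outliers}

This section proves the following theorem.

\begin{theorem}\label{thm:main}
For every fixed $\epsilon>0$, Euclidean \kmo has a randomized polynomial-time $(11/4+\epsilon)$-approximation algorithm.
\end{theorem}

It follows at once from the next two theorems, after rescaling $\epsilon$.

\begin{theorem}\label{thm:pseudo}
Let $L$ be the value of the natural LP. In randomized polynomial time we can find $S\subseteq F$ with $|S|\le k+O(\epsilon^{-6}\log^2(1/\epsilon))$ and $\cost_m(X,S)\le(11/4+O(\epsilon))L$.
\end{theorem}

\begin{theorem}\label{thm:reduction}
Let $b\ge1$ be a fixed integer. Suppose a (randomized) polynomial-time algorithm finds, in every Euclidean instance, at most $k+b$ centers $S$ with $\cost_m(X,S)\le\alpha\cdot\opt_k$. Then Euclidean \kmo has a randomized polynomial-time approximation algorithm with ratio $(1+O(\epsilon))\max\{\alpha,5/2\}$.
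\end{theorem}

We prove Theorem~\ref{thm:pseudo} in Sections~\ref{sec:events}--\ref{sec:budgets}, and Theorem~\ref{thm:reduction} in Section~\ref{sec:extra}. Throughout, $\gamma=11/4$.

\subsection{The Rounding Events}\label{sec:events}

A \emph{state} consists of a set $S$ of open centers, a fractional solution $(x,y)$, and for each client $j$ a measure $g_j$ on $S\cup\{\bot\}$ of total mass $1-u_j$. The symbol $\bot$ stands for being an outlier. The \emph{profile} of the state is $(|S|+|y|,\sum_jg_j(\bot))$. Put
\[ G_j=\sum_{s\in S}g_j(s)c_{sj},\qquad D=\sum_jD_j,\qquad G=\sum_jG_j,\qquad V=\gamma D+G. \]
When we say that some mass of $j$ \emph{falls back}, we mean that it is added to $g_j$ in proportion to the current $g_j$.

Cut $(x,y)$ into pieces, and let $U_l=\max_{j\in C_l}u_j$. A \emph{closing rule} for a piece $l$ consists of numbers $\xi_{li}\in[0,1]$ for all pieces $i$, and $f_{lij}\in[0,\xi_{li}]$ for $j\in C_l\setminus C_i$, such that
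\begin{equation}\label{eq:rule}
\sum_iy_i\xi_{li}=U_l,\qquad \sum_{i\notin F_j}y_if_{lij}=\sum_{i\in F_j}y_i(1-\xi_{li})\quad\text{for all }j\in C_l .
\end{equation}
The loss of the rule is
\[ \loss(l)=\sum_iy_i\Big[\sum_{j\in C_l\setminus C_i}f_{lij}(c_{ij}-\gamma c_{lj})-(1-\xi_{li})\sum_{j\in C_l\cap C_i}(c_{ij}-\gamma c_{lj})_+\Big]. \]

\begin{lemma}\label{lem:loss}
There are closing rules with $\sum_ly_l\,\loss(l)\le(\gamma-1)D$.
\end{lemma}

We prove this in Section~\ref{sec:loss}. The constraints and the loss are linear in $(\xi,f)$, so such rules can be computed by one LP per piece. They define two kinds of \emph{events}.

\begin{itemize}
\item \emph{Opening a piece $i$}, at rate $y_i$. Its location joins $S$, and each piece $l$ loses a fraction $\xi_{li}$ of its mass.

A client $j\in C_i$ moves all of $g_j$ and all of its lost mass to the new center. It also moves its surviving mass on $l$ there, for each $l\in F_j$ with $c_{ij}\le\gamma c_{lj}$.

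A client $j\notin C_i$ moves, for each $l\in F_j$, mass $y_lf_{lij}$ to the new center. The rest of the lost mass, $y_l(\xi_{li}-f_{lij})$, falls back.
\item \emph{Dropping a piece $l$}, at rate $1-U_l$. The piece is deleted, and its clients' mass on it falls back.
\end{itemize}
After an event we merge the pieces of each facility again. By \eqref{eq:rule}, the mass of $j$ on a piece $l\in F_j$ falls back at total rate
\begin{equation}\label{eq:fall}
y_l\Big(1-U_l+\sum_{i\notin F_j}y_i(\xi_{li}-f_{lij})\Big)=y_l(1-u_j).
\end{equation}
In particular nothing falls back when $g_j=0$, so the events are well defined.

Let $r_e$ be the rate of an event $e$, and let $\Delta_e$ denote the change that it causes in a quantity. Let $v_e\in\real^2$ be the change of the profile, where an opening always counts as one new center.

\begin{lemma}\label{lem:drift}
In every state, $\sum_er_ev_e=0$, \ $\sum_er_e\Delta_eV\le0$, \ and $\sum_er_e\Delta_eD\le-D$.
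\end{lemma}

\begin{proof}
Each piece $l$ loses mass at rate $y_l(U_l+1-U_l)=y_l$, and opens at rate $y_l$. Hence the first coordinate of the profile has no drift, and the bound for $D$ follows. The measure $g_j$ is erased at rate $u_j$, by the openings in $F_j$. By \eqref{eq:fall}, fallback adds to it at rate $u_jg_j$. So $g_j(\bot)$ has no drift.

Opening $i\in F_j$ changes $\gamma D_j+G_j$ by
\[ c_{ij}-\gamma D_j-G_j-\sum_{l\in F_j}y_l(1-\xi_{li})(c_{ij}-\gamma c_{lj})_+ . \]
Summed with rates $y_i$, the first three terms give $D_j-\gamma u_jD_j-u_jG_j$. Fallback contributes $u_jG_j-\gamma(1-u_j)D_j$. Together these equal $-(\gamma-1)D_j$. What remains are the positive parts above and the moves $f_{lij}$. Over all clients they add up to $\sum_ly_l\loss(l)$, and Lemma~\ref{lem:loss} applies.
\end{proof}

The next lemma says that any set of events can be carried out fractionally at constant-factor cost. We use it only in the analysis.

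\begin{lemma}\label{lem:batch}
Let a state have profile $\pi$, and let $H$ be any set of its events. There is a fractional solution of cost at most $3V$ with profile $\pi+\frac12\sum_{e\in H}r_ev_e$.
\end{lemma}

\begin{proof}
View the state as a fractional solution of cost $D+G$, in which $S$ is fully open. For each $e\in H$, add $r_e/2$ times the change caused by $e$.

The mass of a client on a piece decreases at relative rate at most $2$, and $g_j$ at relative rate at most $1$. So all assignments stay nonnegative. Each event reduces the assignments to a piece at least as much as the mass of the piece. Opening $i$ adds mass $y_i/2$ at its location, and assigns at most that much of any client to it. So the result is a fractional solution, and it has the stated profile.

Finally we bound the rate at which newly placed mass adds cost. Openings in $F_j$ add at most $D_j$, and fallback adds at most $G_j$. By Lemma~\ref{lem:loss} and the definition of the loss, the moves $f_{lij}$ add at most $(\gamma-1)D+\gamma D+D$ in total. The overall rate is therefore at most $(2\gamma+1)D+G\le3V$. The cost is at most $V+3V/2$.
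\end{proof}

\subsection{Bounding the Loss}\label{sec:loss}

We first isolate an inequality in one parameter. Put $h=5/6$.

\begin{claim}\label{clm:scalar}
For each $\xi\in[0,1]$ there are $\eta\in[0,1]$ and $s\in[0,1-\xi]$ such that, for all vectors $a,w$ and all $\lambda\in[0,1]$,
\begin{multline*}
\Big[(1-\xi)\big(1+\tfrac43(1-\eta)^2\big)+\tfrac{63}{80}(\eta-h)^2\Big]\|w\|^2-2\eta\xi\lambda\ip aw\\
-(1-\xi)\|a\|^2-s\big(\|a+w\|^2-\gamma\|a\|^2\big)\ \le\ \tfrac78\|w\|^2 .
\end{multline*}
\end{claim}

\begin{proof}
For $\xi=1$ take $\eta=s=0$. The left side is then $\frac{35}{64}\|w\|^2$.

Now let $\xi<1$. Provided that $1-\xi-\frac74s>0$, maximizing over $a$ and $\lambda$ bounds the left side by $\Phi\|w\|^2$, where
\[ \Phi=1-\xi-s+\frac{(\eta\xi+s)^2}{1-\xi-\frac74s}+\tfrac43(1-\xi)(1-\eta)^2+\tfrac{63}{80}(\eta-h)^2 . \]

For $\xi\le1/5$, take $\eta=15/16$ and $s=\frac29(1-5\xi)$. Then $\Phi$ is convex in $\xi$. It is less than $0.873$ at $\xi=0$, and less than $0.857$ at $\xi=1/5$.

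For $\xi>1/5$, take $s=0$. Put $A=\xi^2/(1-\xi)$, $B=\frac43(1-\xi)$ and $C=\frac{63}{80}$, and take $\eta=(B+Ch)/(A+B+C)$. Then
\[ \Phi=1-\xi+\frac{AB+ACh^2+BC(1-h)^2}{A+B+C}. \]
With $t=\xi/(1-\xi)>1/4$, clearing denominators turns $\Phi\le7/8$ into
\[ 630t^3-2527t^2+3318t-565\ge0 . \]
This cubic is concave on $[1/4,1]$ and positive at both endpoints. It is positive for $t\ge1$ because $630t^2-2527t+3318>783$ for all $t$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:loss}]
Fix a piece $l$ and drop it from the subscripts of $U$, $\xi$ and $f$. For each piece $i$, let $J_i=C_l\cap C_i$ and $Q_i=C_l\setminus C_i$.

\emph{The rule.} Consider weights $\lambda\in[0,1]^{C_l}$ with $\lambda_j=1$ whenever $u_j=U$. Define
\[ \xi_i=\frac{|J_i|}{|J_i|+\lambda(Q_i)},\qquad A_j=\sum_{i\in F_j}y_i\xi_i\le u_j . \]
The denominator is at least $1$. Replacing $\lambda_j$ by $(u_j-A_j)/(U-A_j)$, for all $j$ with $u_j<U$, is a continuous map of this set of weights to itself. By Brouwer's theorem it has a fixed point. There, for all $j\in C_l$,
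\begin{equation}\label{eq:fixed}
\lambda_j(U-A_j)=u_j-A_j .
\end{equation}
Put $U'=\sum_iy_i\xi_i$. Since $\xi_i\lambda(Q_i)=(1-\xi_i)|J_i|$, we have
\[ \sum_j\lambda_j(U'-A_j)=\sum_iy_i\xi_i\lambda(Q_i)=\sum_iy_i(1-\xi_i)|J_i|=\sum_j(u_j-A_j). \]
Comparing with \eqref{eq:fixed} gives $U'=U$. Thus $\xi_i$ and $f_{ij}=\lambda_j\xi_i$ satisfy \eqref{eq:rule}.

Put $\omega_{pi}=\lambda_p+(1-\lambda_p)(1-\xi_i)$. Equation \eqref{eq:fixed} also gives, for each $p\in C_l$,
\begin{equation}\label{eq:omega}
(1-\lambda_p)\sum_{i\in F_p}y_i(1-\xi_i)=\lambda_p(U-u_p),\qquad \sum_{i\in F_p}y_i\omega_{pi}=\lambda_pU .
\end{equation}

\emph{Charging the displaced clients to the shared clients.} Identify pieces with their locations. Let $a_j=j-l$ and $w_i=l-i$, so that $c_{lj}=\|a_j\|^2$ and $c_{ij}=\|a_j+w_i\|^2$. Let $\bar a$ be the $\lambda$-weighted mean of the vectors $a_j$, $j\in C_l$. Take $\eta_i$ and $s_i$ from Claim~\ref{clm:scalar} for $\xi_i$. For $q\in Q_i$,
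\begin{align*}
c_{iq}-\gamma c_{lq}&=\|w_i\|^2+2\ip{a_q}{w_i}-\tfrac74\|a_q\|^2\\
&\le\big(1+\tfrac43(1-\eta_i)^2\big)\|w_i\|^2+2\eta_i\ip{a_q}{w_i}-\|a_q\|^2 .
\end{align*}
We sum this with weights $y_i\xi_i\lambda_q$. The three terms become sums over the sets $J_i$ by the three identities
\begin{gather*}
\xi_i\lambda(Q_i)=(1-\xi_i)|J_i|,\qquad
\xi_i\sum_{q\in Q_i}\lambda_qa_q=\sum_{p\in J_i}\big(\omega_{pi}\bar a-\xi_i\lambda_pa_p\big),\\
\sum_iy_i\xi_i\sum_{q\in Q_i}\lambda_q\|a_q\|^2=\sum_iy_i(1-\xi_i)\sum_{p\in J_i}\|a_p\|^2 .
\end{gather*}
The second follows from the first and $\sum_j\lambda_j(a_j-\bar a)=0$. The third follows from \eqref{eq:rule}. Now use $(1-\xi_i)t_+\ge s_it$ on the positive parts in the loss, and apply Claim~\ref{clm:scalar}. This gives
\begin{equation}\label{eq:mid}
\loss(l)\le\sum_{p\in C_l}\sum_{i\in F_p}y_i\Big[\big(\tfrac78-\tfrac{63}{80}(\eta_i-h)^2\big)\|w_i\|^2+2\omega_{pi}\eta_i\ip{\bar a}{w_i}\Big].
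\end{equation}

\emph{The terms containing $\bar a$.} Let $z_{pi}=\eta_iw_i+ha_p$. Add to \eqref{eq:mid} the quantity $2hU\sum_p\lambda_p\ip{\bar a}{a_p-\bar a}$, which is zero. By \eqref{eq:omega}, the terms containing $\bar a$ then add up to $\sum_pT_p$, where
\[ T_p=2\Big\langle\bar a,\sum_{i\in F_p}y_i\omega_{pi}z_{pi}\Big\rangle-2hU\lambda_p\|\bar a\|^2 . \]
In the rest of the proof, sums over $i$ run over $F_p$. Suppose $\lambda_p>0$. We complete the square, use convexity, and then use Cauchy--Schwarz with \eqref{eq:omega} and $u_p\le U\le1$:
\begin{align*}
T_p&\le\frac{\|\sum_iy_i\omega_{pi}z_{pi}\|^2}{2hU\lambda_p}
\le\frac{\lambda_p\|\sum_iy_iz_{pi}\|^2+(1-\lambda_p)\|\sum_iy_i(1-\xi_i)z_{pi}\|^2}{2hU\lambda_p}\\
&\le\frac{\|\sum_iy_iz_{pi}\|^2}{2hu_p}+\frac{1-u_p}{2h}\sum_iy_i\|z_{pi}\|^2 .
\end{align*}
If $\lambda_p=0$, then $\omega_{pi}=0$ on $F_p$ by \eqref{eq:omega}. So $T_p=0$, and the last bound holds as well.

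Let $E_p=\sum_iy_i(p-i)$, which does not depend on $l$. Then $\sum_iy_iz_{pi}=hE_p+\sum_iy_i(\eta_i-h)w_i$. Since $2h=\frac{25}{63}+\frac{80}{63}$, Cauchy--Schwarz gives
\[ \frac{\|\sum_iy_iz_{pi}\|^2}{2hu_p}\le\frac74\cdot\frac{\|E_p\|^2}{u_p}+\frac{63}{80}\sum_iy_i(\eta_i-h)^2\|w_i\|^2 . \]
Also $z_{pi}=\eta_i(p-i)+(h-\eta_i)(p-l)$, and $\eta_i^2+(h-\eta_i)^2\le\frac{37}{36}$. Hence $\|z_{pi}\|^2/(2h)\le\frac78(c_{ip}+c_{lp})$. Substituting into \eqref{eq:mid},
\[ \loss(l)\le\sum_{p\in C_l}\Big[\frac78\sum_iy_i\|l-i\|^2+\frac74\cdot\frac{\|E_p\|^2}{u_p}+\frac78(1-u_p)\sum_iy_i(c_{ip}+c_{lp})\Big]. \]

\emph{Summing over the pieces.} Multiply by $y_l$ and sum over $l$. We have $\sum_{l,i\in F_p}y_ly_i\|l-i\|^2=2u_pD_p-2\|E_p\|^2$. So the terms $\|E_p\|^2$ cancel, and client $p$ contributes $\frac74(u_p+u_p(1-u_p))D_p\le\frac74D_p$.
\end{proof}

\subsection{Controlling Both Budgets}\label{sec:budgets}

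If $L=0$, then Proposition~\ref{prop:kls} already proves Theorem~\ref{thm:pseudo}, so assume $L>0$. The initial state is an optimal LP solution, with $S=\emptyset$ and $g_j(\bot)=1-u_j$. It has $V=\gamma L$ and a profile $\pi_0\le(k,m)$. Set
\[ t^*=\ln(12/\epsilon^2),\qquad \delta=\frac{\epsilon^5}{288t^*},\qquad b=\Big\lceil\frac{144t^*}{\epsilon\delta}\Big\rceil . \]

\paragraph{A norm for the deviations.}
Let $K$ be the set of $v\in\real^2$ such that, for each of the two signs, some fractional solution of cost at most $9L$ has profile at most $\pi_0+(b,0)\pm v$. This set is compact, convex and symmetric, and it contains $(b,0)$.

By linear programming, find $p\in K$ with the largest first coordinate, and $q=(0,q_2)\in K$ with the largest $q_2$. If $q_2=0$, call $K$ \emph{degenerate} and reset $q=(0,1)$. Write each $v\in\real^2$ as $\ell_1(v)p+\ell_2(v)q$, and put $N(v)=|\ell_1(v)|+|\ell_2(v)|$.

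For $v\in K$ we have $|\ell_1(v)|\le1$, and hence $(v-\ell_1(v)p)/2\in K$. Therefore $|\ell_2(v)|\le2$, and $\ell_2(v)=0$ if $K$ is degenerate. Conversely, $N(v)\le1$ implies $v\in K$, provided that $\ell_2(v)=0$ in the degenerate case.

\paragraph{The process.}
We run a Markov process in continuous time. For an event $e$, let $\phi_e=\min\{1,\delta/N(v_e)\}$. The event occurs at rate $r_e/\phi_e$. When it occurs, we apply only $\phi_e$ times its change to $(x,y,g)$. If it is an opening, the new center joins $S$ in full. The result is again a state. We call an occurrence with $\phi_e<1$ \emph{damped}. We stop at time $t^*$, or right after the $b$-th damped occurrence if that comes first.

Let $Z$ be the sum of the \emph{jumps} $\phi_ev_e$ so far. The current profile is at most $\pi_0+Z+(b,0)$. Damping does not change any drift. So by Lemma~\ref{lem:drift}, $Z$ is a martingale, and $V$ and $e^tD$ are supermartingales up to the stopping time.

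\begin{lemma}\label{lem:variation}
The expected sum of $N(\phi_ev_e)$ over all occurrences is at most $12t^*$. If $K$ is degenerate, then $\ell_2(Z)=0$ almost surely.
\end{lemma}

\begin{proof}
Fix a time $t$ and $\ell\in\{\ell_1,\ell_2\}$. Regard a stopped state as having no events. Apply Lemma~\ref{lem:batch} to the state at time $t$, with $H=\{e:\ell(v_e)>0\}$, and average over the randomness. We get a fractional solution of cost at most $3\gamma L<9L$, whose profile is at most $\pi_0+(b,0)+v$, where
\[ v=\tfrac12\,\mathbb E\sum_{e\in H}r_ev_e . \]
Since $\sum_er_ev_e=0$, the complement of $H$ gives the same statement for $-v$. Thus $v\in K$, and
\[ \mathbb E\sum_er_e|\ell(v_e)|=4\ell(v)\le4\max_K\ell . \]
Add these bounds for $\ell_1$ and $\ell_2$, and integrate over $t\in[0,t^*]$. In the degenerate case the bound for $\ell_2$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
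Every jump has norm at most $\delta$, with equality if it is damped. Each of the following bad outcomes has probability at most $\epsilon/12$.
\begin{itemize}
\item The process stops early. By Lemma~\ref{lem:variation}, this has probability at most $12t^*/(\delta b)$.
\item At the end, $N(Z)>\epsilon^2$. Martingale increments are orthogonal, so $\mathbb E\,N(Z)^2\le2\,\mathbb E[\ell_1(Z)^2+\ell_2(Z)^2]\le24t^*\delta$.
\item The process reaches time $t^*$ with $D>\epsilon L$. This has probability at most $e^{-t^*}/\epsilon$.
\end{itemize}
By Markov's inequality, the final $V$ is at most $(1+\epsilon)\gamma L$ with probability at least $\epsilon/2$. So with probability at least $\epsilon/4$ this bound holds and no bad outcome occurs. Assume that this is the case. We finish with two applications of Proposition~\ref{prop:kls}.

First we round the remaining fractional part $(x,y)$. Use unit demands, $w_j=g_j(\bot)/(1-u_j)$ and $w'_j=G_j/(1-u_j)$, with $w_j=w'_j=0$ if $u_j=1$. Spread the unserved fraction of each client in proportion to $g_j$. This gives a set $S_1=S\cup T$, and served fractions $\sigma_j\in[0,1]$, such that
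\begin{gather*}
A:=\sum_j\sigma_j\dist(j,S_1)^2\le G+100D\le(\gamma+O(\epsilon))L,\\
\Big(|S_1|,\sum_j(1-\sigma_j)\Big)\le\pi_0+Z+(b+6,0).
\end{gather*}

Next we cancel $Z$. The vector $v=-(1-\epsilon^2)Z/\epsilon^2$ lies in $K$. So we can find a fractional solution $(x',y')$ of cost at most $9L$ and profile at most $\pi_0+(b,0)+v$.

Form an auxiliary instance with two copies of each client $j$. One has demand $\sigma_j$ and sits at the center of $S_1$ nearest to $j$. The other has demand $1-\sigma_j$ and sits at $j$. Outlier mass is weighted by demand. In this instance $S_1$ serves the first copies at cost zero. The solution $(x',y')$, applied to both copies, costs at most $2A+18L$. Mix these two solutions with weights $1-\epsilon^2$ and $\epsilon^2$. The mixture has cost $O(\epsilon^2)L$ and profile at most $(k+b+6,m)$.

Round the mixture by Proposition~\ref{prop:kls}, with $w$ equal to the demands. We get at most $k+b+12$ centers $S_2$, which serve all but at most $m$ units of demand at auxiliary cost $O(\epsilon^2)L$. Move the copies back. By Minkowski's inequality, the cost becomes at most $(\sqrt A+O(\epsilon)\sqrt L)^2\le(\gamma+O(\epsilon))L$. Since $m$ is an integer, serving the $|X|-m$ clients nearest to $S_2$ costs no more.

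We repeat the algorithm $O(\epsilon^{-1}\log n)$ times and keep the cheapest output with at most $k+b+12$ centers. The running time is discussed in Section~\ref{sec:bits}.
\end{proof}

\subsection{Removing the Extra Centers}\label{sec:extra}

We now prove Theorem~\ref{thm:reduction}. Write $\opt=\opt_k$. If $k\le b$, we try all solutions. If $\opt=0$, the $k$ facilities with the most co-located clients are optimal. If $\opt_{k-b}\le(1+\epsilon)\opt$, it suffices to run the given algorithm with $k-b$ in place of $k$. We return the best solution over all cases, so we may assume that $k>b$ and
\begin{equation}\label{eq:stable}
\opt_{k-b}>(1+\epsilon)\opt>0 .
\end{equation}
Guess $\Gamma\in[\opt,2\opt]$. In this subsection, put $\delta=\epsilon/(8b)$ and $M=\epsilon^4\delta\Gamma/8$.

Fix an optimal set $O$ of centers with nonempty clusters, and a rule for breaking ties in distances. For $o\in O$, let $n_o$ be the size of its cluster, and let $s_o=\dist(o,O\setminus\{o\})$.

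\paragraph{Anchors.}
For $p\in F$, let $r(p)$ be the least $r$ with $r^2|B(p,r)|\ge M$, where $B(p,r)$ is the multiset of clients within distance $r$ of $p$. Scan $F$ in order of increasing $r(p)$. Make $p$ an \emph{anchor} if all earlier anchors are farther than $2r(p)/\epsilon$ from it. Then every facility $p$ has an anchor within distance $2r(p)/\epsilon$. Distinct anchors satisfy
\begin{equation}\label{eq:sep}
\|a-a'\|>\tfrac2\epsilon\max\{r(a),r(a')\}.
\end{equation}

Call an anchor $a$ \emph{attached} to its nearest center in $O$ if $\dist(a,O)\le r(a)/\epsilon$, and \emph{detached} otherwise. By \eqref{eq:sep}, at most one anchor is attached to each center. Let $W$ consist of the $\lceil21\Gamma/M\rceil$ detached anchors nearest to $O$, and let $R=\max_{a\in W}\dist(a,O)$. If there are fewer detached anchors than that, let $W$ contain them all and put $R=\infty$. Let $O_W\subseteq O$ be the set of centers nearest to the anchors in $W$.

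\begin{claim}\label{clm:supply}
If $R<\infty$, then at least $10\Gamma/R^2$ outliers of the optimal solution are within distance $(1+\epsilon)R$ of $O_W$.
\end{claim}

\begin{proof}
The balls $B(a,r(a))$, $a\in W$, are disjoint by \eqref{eq:sep}. Since $a$ is detached, a client $j$ in its ball has $r(a)\le\dist(j,O)\le\dist(j,O_W)\le(1+\epsilon)R$. So the values $\dist(j,O)^2$ sum to at least $M$ in each ball, and to at least $21\Gamma$ in total. Inliers account for at most $\Gamma$ of this, and each outlier for at most $2R^2$.
\end{proof}

Call $o\in O$ \emph{ordinary} if $o\notin O_W$, its cluster costs at most $M/2$, and $n_o\min\{s_o,R\}^2\ge\delta\Gamma$. Let $O^*$ be the set of all other centers of $O$.

\begin{claim}\label{clm:few}
$|O^*|=O(b/\epsilon^5)$.
\end{claim}

\begin{proof}
The first two conditions fail for $O(\Gamma/M)=O(b/\epsilon^5)$ centers. Consider the centers that satisfy both.

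Suppose $3b$ of them have $n_os_o^2<\delta\Gamma$. The graph that joins each center of $O$ to one nearest other center is $3$-colorable. So we can close $b$ of these centers, all of one color, and send their clusters to their nearest neighbors. Each moved cluster costs at most $(\sqrt{M/2}+\sqrt{\delta\Gamma})^2\le4\delta\Gamma$. The total increase is at most $\epsilon\opt$, which contradicts \eqref{eq:stable}.

Suppose $b$ of them have $n_oR^2<\delta\Gamma$. Close them, discard their clients, and serve equally many outliers from Claim~\ref{clm:supply}. This costs at most $2b\delta\Gamma\le\epsilon\opt$, which again contradicts \eqref{eq:stable}.
\end{proof}

Let $o$ be ordinary. At least half of its clients are within squared distance $M/n_o$ of it, so $r(o)^2\le2M/n_o$. Hence there is an anchor $a(o)$ with
\begin{equation}\label{eq:anchor}
\|o-a(o)\|\le\epsilon\sqrt{\delta\Gamma/n_o}\le\epsilon\min\{s_o,R\}.
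\end{equation}
The center nearest to $a(o)$ is $o$. If $a(o)$ were detached, it would lie in $W$, and $o$ would lie in $O_W$. So $a(o)$ is the unique anchor attached to $o$.

The algorithm guesses $O^*$, $W$, $R$, and the anchors attached to $O^*$. There are $n^{O(b/\epsilon^5)}$ possibilities. It deletes the anchors in $W$ and those attached to $O^*$. If no anchor remains, then $O=O^*$ and we are done.

Put $\rho=(1-\epsilon)R$. Each remaining anchor is either $a(o)$ for an ordinary $o$, or a \emph{decoy}, which is at distance at least $R$ from $O$. By \eqref{eq:anchor}, a decoy is at distance at least $\rho$ from every $a(o)$. If $R=\infty$, there are no decoys.

\paragraph{Random cells.}
We assign each client $j$ to a remaining anchor. If $R=\infty$, we take the nearest one. Otherwise, we scan the anchors in order of increasing distance from $j$. We \emph{list} an anchor $a$ if $t_a:=\|j-a\|^2/\rho^2<2/5$ and $a$ is at distance at least $\rho$ from all anchors listed before it. We assign $j$ to a listed anchor $a$ with probability
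\[ 1-\frac32\cdot\frac{t_a}{1-t_a}, \]
and to its nearest anchor with the remaining probability.

These numbers are positive, and we check that they sum to at most $1$. Suppose $\nu\ge2$ anchors are listed. The sum of their pairwise squared distances is at most $\nu\sum_a\|j-a\|^2$, so $\sum_at_a\ge(\nu-1)/2$. By convexity,
\[ \frac32\sum_a\frac{t_a}{1-t_a}\ge\frac32\cdot\frac{\nu(\nu-1)}{\nu+1}\ge\nu-1 , \]
as required.

The clients assigned to one anchor form a \emph{cell}. A solution \emph{respects the cells} if it opens $O^*$, chooses at most one further facility for each cell and at most $k-|O^*|$ in total, and serves every inlier from $O^*$ or from the facility of its own cell. The cheapest such solution with at most $m$ outliers can be found in polynomial time. For each cell, each choice of facility and each number of inliers, we take the cheapest clients. We then combine the cells by dynamic programming over the numbers of facilities and inliers used so far.

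\begin{lemma}\label{lem:cells}
The cheapest solution that respects the cells has expected cost at most $(5/2+O(\epsilon))\opt$.
\end{lemma}

\begin{proof}
Give each ordinary center $o$ to the cell of $a(o)$. The clusters of $O^*$ keep their centers. Let $j$ be an inlier of an ordinary center $o$, and put $d_j=\|j-o\|$.

Call an anchor \emph{good} for $j$ if it is not a decoy and is no farther from $j$ than $a(o)$. Suppose $j$ is assigned to a good anchor $a(o')$. Then we serve $j$ from $o'$. If $o'\ne o$, then \eqref{eq:anchor} gives
\[ \|j-o'\|\le d_j+2\epsilon\|o-o'\|\le d_j+2\epsilon(d_j+\|j-o'\|). \]
So in either case $j$ costs at most $(1+O(\epsilon))d_j^2$. If the anchor of $j$ is not good, we say that $j$ \emph{fails}. We then discard $j$ and serve one of the outliers of Claim~\ref{clm:supply} from $O_W\subseteq O^*$, at cost at most $(1+O(\epsilon))\rho^2$.

If $R=\infty$, no client fails. Otherwise put $t=\|j-a(o)\|^2/\rho^2$.

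Suppose first that $t<1/9$. The anchor nearest to $j$ is at distance less than $2\rho/3$ from $a(o)$, so it is good. It is the only listed anchor, because $1/3+\sqrt{2/5}<1$. Thus $j$ cannot fail.

Now suppose that $t\ge1/9$. By \eqref{eq:anchor}, $d_j$ is within a factor $1\pm6\epsilon$ of $\sqrt t\,\rho$. In particular $d_j^2\ge R^2/10$. So there are at most $10\Gamma/R^2$ such clients, and Claim~\ref{clm:supply} has enough replacements for all of them. If $t\ge2/5$, then both success and failure cost at most $(5/2+O(\epsilon))d_j^2$. If $t<2/5$, then $a(o)$ is listed, or it is at distance less than $\rho$ from an anchor listed earlier. In both cases some good anchor $a$ is listed, and $t_a\le t$. Up to a factor $1+O(\epsilon)$, the expected cost is then at most
\[ \Big(t+\frac32\cdot\frac t{1-t}\cdot(1-t)\Big)\rho^2=\frac52\,t\rho^2 . \]
Summing over the inliers proves the lemma.
\end{proof}

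By Markov's inequality, $O(\epsilon^{-1}\log n)$ independent choices of the cells give cost at most $(5/2+O(\epsilon))\opt$ with high probability. This completes the proof of Theorem~\ref{thm:reduction}.

\subsection{Ensuring Polynomial Running Time}\label{sec:bits}

In Section~\ref{sec:budgets} there are at most $n^2$ pieces at any time, so the undamped events have total rate at most $2n^2$. The expected number of occurrences is therefore at most $2n^2t^*+b$. Cutting off a run at a polynomial multiple of this number changes the success probability negligibly.

To keep the numbers short, open one arbitrary extra center at the start. After each occurrence, round all entries of $x$, $y$ and $g$ down to multiples of $2^{-B}$, and assign the lost client mass to that center. This preserves $x_{ij}\le y_i$. It increases neither $D$ nor the profile, and it increases $V$ by at most $n^{O(1)}2^{-B}\max_{i,j}c_{ij}$. Since $L>0$ is the value of an LP of polynomial size, a polynomial $B$ makes the total increase less than $\epsilon L$.

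The analysis then goes through with two changes. The offset $(b,0)$ becomes $(b+1,0)$, and the bound on $\mathbb E\,V$ becomes $(\gamma+\epsilon)L$, which is still less than $3L$. The parameters $t^*$ and $\delta$ may be rounded up and down, respectively, to rationals. The waiting times and the random choices can be sampled with exponentially small error.

\section{Extensions}

\subsection{Centers Anywhere in $\real^d$}
Let $F$ be the set of means of all multisets of $\lceil1/\epsilon\rceil$ clients. The mean of that many independent uniform samples from a cluster serves the cluster at expected cost at most $1+\epsilon$ times its optimal cost \cite{IKI}. So restricting the centers to $F$ loses a factor of at most $1+\epsilon$, and $F$ has polynomial size. Hence Theorem~\ref{thm:main} also holds when the centers are unrestricted.

\subsection{Kernels and Costs of Negative Type}
The algorithm reads only the pairwise squared distances on $X\cup F$. Coordinates appear only in the analysis. Theorem~\ref{thm:main} therefore applies to every rational cost matrix that can be realized by squared Euclidean distances. This includes kernel \kmeans with outliers, and \kmed with outliers in $\ell_1$ with a given set of facilities.

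\section{Concluding Remarks}

We have approximated Euclidean \kmo within $11/4+\epsilon$ in polynomial time, without relaxing either budget. The optimal ratio remains open. With a given set of facilities, the Johnson Coverage Hypothesis implies a lower bound of about $1.73$, already for $m=0$ \cite{CKL}. By Theorem~\ref{thm:reduction}, further progress down to $5/2$ may use a constant number of extra centers for free.

It would also be interesting to reach the same ratio for the colorful version studied in \cite{AISX}, where each color has its own outlier budget. Our replacement argument does not apply there, since the available outliers may have the wrong color.

\begin{thebibliography}{99}
\small
\bibitem{AISX} A.~Agrawal, T.~Inamdar, S.~Saurabh and J.~Xue. Clustering what matters: optimal approximation for clustering with outliers. arXiv:2212.00696, 2022.
\bibitem{Anand} A.~Anand, M.~Charikar, V.~Cohen-Addad, R.~Gao, F.~Grandoni, E.~Lee, A.~Sharma and E.~van Wijland. Spectral dual fitting for $k$-means. arXiv:2607.14654, 2026.
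\bibitem{ABS} P.~Awasthi, A.~Blum and O.~Sheffet. Stability yields a PTAS for $k$-median and $k$-means clustering. FOCS 2010.
\bibitem{Ball} K.~Ball. Markov chains, Riesz transforms and Lipschitz maps. \emph{Geom.\ Funct.\ Anal.} 2, 1992.
\bibitem{BGHLSVWW} J.~Byrka, Y.~Guo, Y.~S.~Hu, S.~Li, Y.~Shin, P.~Vajanopath, C.~Wan and Z.~Wang. Iterative randomized rounding for $k$-median in general and Euclidean metrics. arXiv:2610.31229, 2026.
\bibitem{BGHLWW} J.~Byrka, Y.~Guo, Y.~Hu, S.~Li, C.~Wan and Z.~Wang. $k$-Clustering via iterative randomized rounding. arXiv:2604.06046, 2026.
\bibitem{CKMN} M.~Charikar, S.~Khuller, D.~M.~Mount and G.~Narasimhan. Algorithms for facility location problems with outliers. SODA 2001.
\bibitem{Chen} K.~Chen. A constant factor approximation algorithm for $k$-median clustering with outliers. SODA 2008.
\bibitem{CKL} V.~Cohen-Addad, Karthik C.~S. and E.~Lee. Johnson Coverage Hypothesis: inapproximability of $k$-means and $k$-median in $\ell_p$-metrics. SODA 2022.
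\bibitem{IKI} M.~Inaba, N.~Katoh and H.~Imai. Applications of weighted Voronoi diagrams and randomization to variance-based $k$-clustering. SoCG 1994.
\bibitem{JMS} K.~Jain, M.~Mahdian and A.~Saberi. A new greedy approach for facility location problems. STOC 2002.
\bibitem{Jiang} T.~Jiang. A combinatorial $(9+\epsilon)$-approximation for $k$-means with outliers. arXiv:2612.26117, 2026.
\bibitem{KLS} R.~Krishnaswamy, S.~Li and S.~Sandeep. Constant approximation for $k$-median and $k$-means with outliers via iterative rounding. STOC 2018.
\bibitem{LS} S.~Li and O.~Svensson. Approximating $k$-median via pseudo-approximation. \emph{SIAM J.\ Comput.} 45, 2016.
\bibitem{MP} R.~R.~Mettu and C.~G.~Plaxton. The online median problem. \emph{SIAM J.\ Comput.} 32, 2003.
\end{thebibliography}

\end{document}
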